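\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{nota}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
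\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On the algebraic K-theory and Hodge theory of Morava K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every smooth and proper algebra $A$ of chromatic height $n$ a perfect module $V(A)$ over Morava E-theory of height $n+1$. A profinite group acts on $V(A)$ with homotopy fixed points $L_{K(n+1)}\K(A)$. We prove that $V$ satisfies a K\"unneth formula and that its base change to height $n$ is the Hochschild homology of $A$. For suitable multiplications, this applies to Morava K-theory at all heights and primes. It describes the top chromatic layer of its algebraic K-theory as the cohomology of a Galois representation, which has rank one for the Azumaya forms, and it proves redshift without computing syntomic cohomology. As an application of our methods, we show that the Hodge-to-de Rham spectral sequence of a smooth and proper algebra over Morava E-theory degenerates integrally. The case of height one implies the degeneration conjecture of Kontsevich and Soibelman for $\Z/2$-graded DGAs.
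\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over an ordinary field, $K(1)$-local algebraic K-theory is Galois cohomology. For a smooth and proper variety, work of Thomason \cite{Tho85} expresses it, under mild hypotheses, as the homotopy fixed points of the absolute Galois group acting on a perfect module over $p$-adic complex K-theory. When the field is $p$-adic, the Hodge--Tate decomposition \cite{Fal88} identifies a scalar extension of this module with Hodge cohomology. Ausoni and Rognes conjectured that the algebraic K-theory of commutative $K(n)$-local ring spectra is also Galois cohomology, with the Morava E-theory $E_{n+1}$ in the role of complex K-theory \cite{AR08}.

The fields of height $n$ are the Morava K-theories, and none of them is an $\bE_\infty$-ring. What is known about their algebraic K-theory has come from computation. Ausoni and Rognes determined the mod $(p,v_1)$ homotopy of $\K(K(1))$ for $p\geq5$ \cite{AR12}. Angelini-Knoll, Hahn and Wilson computed the mod $(p,\dots,v_{n+1})$ syntomic cohomology of $k(n)$ at all heights, and they deduced redshift and the Lichtenbaum--Quillen property \cite{AHW24}. Building on this, Angelini-Knoll and Bay{\i}nd{\i}r found the orders of the groups $\K_t(k(n))$ for $t\not\equiv0,1$ modulo $2p-2$ \cite{AB26}. The ultimate goal stated in \cite{AHW24} is to identify the spectrum $\K(K(n))$ itself. That paper also notes that no proof of redshift for $K(n)$ is known that avoids detailed computation, and it proposes the study of the $2$-periodic forms.

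In this work, we prove analogues at height $n$ of Thomason's theorem and of the Hodge--Tate decomposition for noncommutative rings. The relevant hypothesis is that the ring be smooth and proper in a $K(n)$-local sense. Although Morava K-theory looks like a closed point of the Lubin--Tate space, it can satisfy this hypothesis, and this is how we approach its algebraic K-theory.

\subsection{Results and methods}

We fix a prime $p$ and a height $n\geq1$, and we put $q=p^{n+1}$. Let $E_n$ and $E_{n+1}$ be the Lubin--Tate theories of the Honda formal groups over $\bF_{p^n}$ and $\bF_q$, with extended stabilizer groups $\bG_n$ and $\bG_{n+1}$. Our base ring is $R=E_n^{hH}$ for a closed subgroup $H\subset\bG_n$. Examples are $E_n$, the completed Johnson--Wilson spectrum $\widehat{E(n)}$ and the $K(n)$-local sphere. Let $\bM$ be a finite spectrum of type $n$.

\begin{defn}\label{def:sp}
An $\bE_1$-$R$-algebra $A$ is \emph{smooth and proper} if $A\otimes\bM$ is perfect both as an $R$-module and as an $A\otimes_RA^{\op}$-module.
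\end{defn}

This includes the algebras that are smooth and proper in the usual sense, and the $K(n)$-local Azumaya algebras of Hopkins and Lurie \cite{HL17}.

The group $\bG_{n+1}$ acts on the coordinate ring $\bF_q[[x]]$ of its formal group. Let $F$ be the completed perfection of $\bF_q((x))$ and let $C$ be a completed algebraic closure of $F$. The continuous automorphisms of $C$ that extend an element of $\bG_{n+1}$ form a profinite group $\Pi$, with
\[1\to\Gal_F\to\Pi\to\bG_{n+1}\to1.\]
The field $F$ carries an equivariant formal group of height $n$, whose monodromy is a surjection $\rho\colon\Pi\to\bG_n$. Its Lubin--Tate theory $E_n(C)$ receives maps from both $E_n$ and $E_{n+1}$; see Section~\ref{sec:char}. We put $\Gamma=\rho^{-1}(H)$. Our main theorem is the following.

\begin{thmx}[Galois representations and the Hodge--Tate comparison]\label{thm:A}
To every smooth and proper $R$-algebra $A$ one can attach a perfect $E_{n+1}$-module $V(A)$, with a continuous semilinear action of $\Gamma$, such that there are natural equivalences
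\begin{enumerate}
\item $V(R)\simeq E_{n+1}$ and $V(A\otimes_RB)\simeq V(A)\otimes_{E_{n+1}}V(B)$,
\item $L_{K(n+1)}\K(A)\simeq V(A)^{h\Gamma}$,
\item $V(A)\otimes_{E_{n+1}}E_n(C)\simeq L_{K(n)}\big(\HH(A/R)\otimes_RE_n(C)\big)$.
\end{enumerate}
\end{thmx}

By (3), the Hochschild homology of $A$, which has height $n$, determines the generic rank of the representation that governs its K-theory at height $n+1$. For Morava K-theory we obtain the next result.

\begin{corx}[K-theory of Morava K-theory]\label{cor:B}
\leavevmode
\begin{enumerate}
\item Let $K_n=E_n/(p,u_1,\dots,u_{n-1})$ carry an Azumaya $E_n$-algebra structure. Then $V(K_n)\simeq\Sigma^nE_{n+1}$. Hence
\[L_{K(n+1)}\K(K_n)\simeq(\Sigma^nE_{n+1})^{h\ker\rho}\]
for a continuous semilinear action of $\ker\rho$ on this free module of rank one.
\item For all $p$ and $n$, the spectrum $K(n)$ admits a smooth and proper $\widehat{E(n)}$-algebra structure. For any such structure,
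\[L_{K(n+1)}\K(k(n))\simeq L_{K(n+1)}\K(K(n))\simeq V^{h\Gamma}\]
for a nonzero perfect $E_{n+1}$-module $V$. If $n=1$, every structure is smooth and proper, and $V$ has generic rank $p-1$.
\end{enumerate}
\end{corx}

For odd $p$, a multiplication on $K_n$ is Azumaya when an associated quadratic form is nondegenerate \cite{Ang08,HL17}, so (1) is the generic case. We also obtain a criterion for redshift that needs no ring structure on $\K(A)$.

\begin{corx}[Redshift]\label{cor:C}
Let $A$ be a smooth and proper $R$-algebra with $L_{K(n)}\HH(A/R)\neq0$. Then $\K(A)$ has height exactly $n+1$. This applies to all Azumaya algebras and to the Morava K-theories of Corollary~\ref{cor:B}.
\end{corx}

Our main tool is a functor $\Psi$, obtained from $\TF(\tau_{\geq0}E_{n+1}\otimes\THH(-))$ by inverting the Frobenius and completing. In the sense of almost mathematics, $\Psi$ is symmetric monoidal on all connective rings (Proposition~\ref{prop:kunneth}). Its vanishing is detected by the K-theory of a polynomial ring (Proposition~\ref{prop:criterion}). By the purity theorem \cite{LMMT24,CMNN24}, it therefore defines a symmetric monoidal invariant of $K(n)$-local rings. This invariant takes smooth and proper algebras to dualizable objects, and we show that dualizable objects with a Frobenius are Galois representations.

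Several ideas are taken from height zero. Perfections recover \'etale cohomology and $K(1)$-local K-theory in \cite{BS22,BCM20}. Section~\ref{sec:frob} is modeled on Scholze's proof of the primitive comparison theorem \cite{Sch13}. The use of dualizability to prove comparison theorems follows \cite{AMN18,Mat20}. The field extension that defines $\rho$ was studied by Gross \cite{Gro79} and Torii \cite{Tor03}, and it is central to recent work on chromatic splitting \cite{BMR26}. Finally, (3) has the shape of Stapleton's transchromatic character \cite{Sta13}, though we do not compare the two maps.

\begin{rem}
Our results are $K(n+1)$-local, so they do not determine the integral groups studied in \cite{AB26}. We do not write down the action of $\Gamma$ on $V(K(n))$. For $n\geq2$, we do not prove that every multiplication on Morava K-theory is smooth.
\end{rem}

\subsection{On the Hodge-to-de Rham spectral sequence}

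Faltings used the Hodge--Tate decomposition to give an algebraic proof of Hodge-to-de Rham degeneration \cite{Fal88}. Our comparison respects circle actions, and it has a similar consequence.

\begin{thmx}[Degeneration over Morava E-theory]\label{thm:D}
Let $A$ be a smooth and proper $E_n$-algebra and let $Y$ be a finite spectrum. Then the $S^1$-homotopy fixed point spectral sequence of $L_{K(n)}\HH(A/E_n)\otimes Y$ degenerates at the $\mathrm{E}_2$-page.
\end{thmx}

There is no condition on the prime, on torsion or on dimension. This contrasts with the degeneration criteria in characteristic $p$ of \cite{Kal17,Mat20,Dev23}.

Kontsevich and Soibelman conjectured degeneration for smooth and proper DGAs in characteristic zero \cite{KS09}. Kaledin proved this in the $\Z$-graded case \cite{Kal17}, and Mathew gave a proof using $\THH$ \cite{Mat20}. Both arguments use that Hochschild homology is bounded. This fails for $\Z/2$-graded DGAs, that is, for algebras over $\Bbbk[u^{\pm1}]$ with $|u|=2$, which is the setting of \cite{KKP08}. We know of no earlier proof in that case.

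\begin{corx}[The $\Z/2$-graded degeneration conjecture]\label{cor:E}
Let $A$ be a $\Z/2$-graded DGA over a field $\Bbbk$ of characteristic zero that is smooth and proper in the usual sense. Then the spectral sequence from the Hochschild homology of $A$ to its periodic cyclic homology degenerates.
\end{corx}

\subsection{Notation and Conventions}\label{sec:not}

We work with $\infty$-categories, and with $p$-complete cyclotomic spectra as in \cite{NS18}.
\begin{enumerate}
\item We write $L=L_{K(n+1)}$, $E=E_{n+1}$, $\bG=\bG_{n+1}$ and $e=\tau_{\geq0}E$. Thus $\pi_*e=W(\bF_q)[[u_1,\dots,u_n]][u]$. Let $I_n=(p,u_1,\dots,u_{n-1})$ and $\fm=(I_n,u_n)$. We choose the coordinate so that $[p](y)$ is the formal sum of $u_ny^{p^n}$ and $y^q$ modulo $I_n$.
\item We fix an $\bE_1$-$e$-algebra structure on $\bar e=e/\fm$, and we write $\bar M=M\otimes_e\bar e$. The valuation ring of $F$ is $\cO$ and its maximal ideal is $\fn$. Continuous functions are denoted by $\Cont(-,-)$.
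\item\label{it:LT} A perfect $\bF_q$-algebra $B$ has a Lubin--Tate theory $E(B)$. A $K(n+1)$-local $\bE_\infty$-$E$-algebra $Z$ is of this form exactly when $\bar Z$ is even and $\pi_0\bar Z$ is perfect. If $Z\neq0$, it maps to $E(\Omega)$ for an algebraically closed field $\Omega$ \cite{BSY22}. Spaces of $\bE_\infty$-maps between Lubin--Tate theories of the same height are discrete. They consist of ring maps together with isomorphisms of formal groups \cite[Theorem 5.0.2]{Lur18}.
\item\label{it:purity} By \emph{purity} we mean that $L\K$ inverts $T(n)\oplus T(n+1)$-equivalences of $\bE_1$-rings, and that $L\K\simeq L\TC$ on connective rings \cite{LMMT24,CMNN24}. The maps $\tau_{\geq0}A\to A$ are such equivalences, and so are the $K(n)$-equivalences of $L_n$-local rings. We also use that $\TC/p$ preserves colimits of connective cyclotomic spectra \cite{CMM21}.
\item For a profinite group $\Gamma$ over $\bG$, item \eqref{it:LT} gives a cosimplicial ring $E(\Cont(\Gamma^\bullet,\bF_q))$. An $E$-module with \emph{continuous semilinear action} is a cartesian module $V^\bullet$ over this ring, and $V^{h\Gamma}=\mathrm{Tot}\,V^\bullet$.
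\end{enumerate}

\section{The perfection of TF}\label{sec:psi}

In this section we construct $\Psi$ and establish its formal properties. We give $e$ the trivial cyclotomic structure, and $M$ denotes a bounded below cyclotomic $e$-module.

\subsection{Construction}

Let $S=e^{hS^1}$, let $t\in\pi_{-2}S$ be the orientation class and put $x=ut$. Since $e$ is complex oriented,
\[M^{hS^1}/t\simeq M,\qquad M^{hS^1}[1/t]\simeq M^{tS^1},\qquad M^{hS^1}\otimes_Se^{tC_p}\simeq M^{tC_p}.\]
The $p$-th power map of the circle induces an $e$-algebra endomorphism $\phi$ of $S$ with $\phi(t)=[p](t)$. The Frobenius $\varphi\colon M^{hS^1}\to M^{tS^1}$ is $\phi$-semilinear. Modulo $\fm$ we have
\begin{equation}\label{eq:phi}
\phi(t)=u^{q-1}t^q,\qquad\phi(x)=x^q.
\end{equation}
Consider the lax symmetric monoidal functor
\[\TF(M)=\lim\big(M^{hS^1}\xrightarrow{\varphi}M^{tS^1}\xleftarrow{\can}M^{hS^1}\xrightarrow{\varphi}M^{tS^1}\xleftarrow{\can}\cdots\big).\]
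It is an $S$-module, where $S$ acts on the $j$-th copy of $M^{hS^1}$ through $\phi^j$, for $j\geq0$. Forgetting the first two terms defines a semilinear endomorphism $\phi$ that covers $\varphi$. The fiber of the projection $\TF(M)\to M^{hS^1}$ is the limit of a tower with layers $\Sigma M_{hS^1}$. It is therefore bounded below, with a bound that depends only on that of $M$. It follows that $\TF(M)/t$ is bounded below and that
\begin{equation}\label{eq:TFt}
\TF(M)[1/t]\simeq M^{tS^1}.
\end{equation}

\begin{cons}
Let $S_\infty=\colim_\phi S$, and let $t_j$ and $x_j=ut_j$ be the images of $t$ and $x$ from the $j$-th term. Put $x_{-j}=[p^j](x_0)$. Modulo $\fm$, we write $x=x_0$, so that $x_j=x^{1/q^j}$. \emph{Complete} will mean $(\fm,x_0)$-complete. We define
\[\bA=S_\infty[1/u]^\wedge,\qquad\Psi^0(M)=\colim_\phi\TF(M),\qquad\Psi(M)=\Psi^0(M)[1/u]^\wedge.\]
By \eqref{eq:phi} we have $\pi_*\bar\bA=\cO[u^{\pm1}]$. Thus $\bA=E(\cO)$, and $\phi$ is induced by the $q$-th power map. The $\bA$-module $\Psi(M)$ has a semilinear automorphism $\phi$. For a complete $\bA$-module $N$, we put $\bD(N)=L(N[1/x_0])$, which is a module over $E(F)$.
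\end{cons}

\subsection{Almost modules}

The map $\cO\to\bF_q$ makes $E$ an idempotent algebra in complete $\bA$-modules. Its fiber $\fa$ is the completed colimit of the free modules $x_j\bA$. A complete module $N$ is \emph{almost zero} if $\fa\hot N=0$, or equivalently if $\fn$ annihilates $\pi_*(\bar N/x)$. In that case $N$ is a module over the $\bA$-algebra $E$, so $\fn$ annihilates $\pi_*\bar N$ and $N[1/x_0]=0$.

Let $\cA$ be the quotient of the category of complete $\bA$-modules by the almost zero ones. It is presentably symmetric monoidal, and it is equivalent to the full subcategory of \emph{local} modules $N\simeq\mathrm{map}(\fa,N)$. In this way, $\bD$ is a lax symmetric monoidal functor on $\cA$.

\begin{lem}\label{lem:bounded}
If $N$ is a bounded below $\bar S_\infty$-module, then every $x_j$ annihilates $\pi_*N$.
\end{lem}
\begin{proof}
For $j\geq0$, the element $x_j=x_{j+l}^{q^l}$ is divisible by $t_{j+l}^{q^l}$. For large $l$, this kills a given class for degree reasons.
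\end{proof}

\begin{lem}\label{lem:faithful}
A tensor product of two nonzero objects of $\cA$ is nonzero.
\end{lem}
\begin{proof}
Suppose that $N$ and $N'$ are not almost zero. Then $\pi_*(\bar N/x)$ and $\pi_*(\bar N'/x)$ contain submodules $\cO/I$ and $\cO/I'$, where $I$ and $I'$ are nonzero and contained in some $(x_j)$. The valuation ring $\cO$ has weak dimension one. Hence $\mathrm{Tor}_1^{\cO}$ is left exact, and the K\"unneth spectral sequence of $\bar N/x\otimes_{\bar\bA}\bar N'/x$ collapses. Its abutment therefore has the subquotient $(I\cap I')/II'$, which is not annihilated by $\fn$.
\end{proof}

\subsection{The K\"unneth formula}

\begin{lem}\label{lem:key}
Let $Q$ be an $\bar S$-module with a semilinear endomorphism $\phi$. Suppose that $Q/t$ is bounded below and that $\phi$ extends to a semilinear endomorphism of $Q[1/t]$. Then $(\colim_\phi Q)/x_0$ is bounded below.
\end{lem}
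\begin{proof}
The map $Q\to Q[1/t]$ is an isomorphism on homotopy in low degrees. So it is enough to see that $x_0$ acts bijectively on $\colim_\phi\pi_*Q[1/t]$. Let $y\in\pi_*Q[1/t]$. By \eqref{eq:phi}, for every $a\geq0$,
\[\phi(y)=u^{a(q-1)}t^{aq}\phi(t^{-a}y).\]
Thus $\phi(y)$ is divisible by every power of $x$. If $x^ay=0$, then $u^at^{-a}y=0$, and the same formula gives $\phi(y)=0$.
\end{proof}

\begin{prop}\label{prop:kunneth}
As a functor to $\cA$, $\Psi$ is symmetric monoidal and preserves colimits of uniformly bounded below diagrams.
\end{prop}
\begin{proof}
The fiber of $S\to\TF(e)$ is bounded below, so $\Psi$ preserves the unit by Lemma~\ref{lem:bounded}. Let $Q$ and $Q'$ be the fibers of
\[\TF(M)\otimes_S\TF(\bar M')\to\TF(M\otimes_e\bar M')\quad\text{and}\quad M^{hS^1}\otimes_S(\bar M')^{hS^1}\to(M\otimes_e\bar M')^{hS^1}.\]
Then $Q/t$ is bounded below. The second map is an equivalence modulo $t$, so $Q'\simeq Q'[1/t]\simeq Q[1/t]$ by \eqref{eq:TFt}. The cyclotomic Frobenius $Q'\to Q'[1/t]$ thus extends $\phi$ to $Q[1/t]$. By Lemmas~\ref{lem:key} and~\ref{lem:bounded}, the fiber of $\Psi(M)\hot\Psi(M')\to\Psi(M\otimes_eM')$ is almost zero. The same argument applies to the fiber of $\colim\TF(\bar M_\alpha)\to\TF(\colim\bar M_\alpha)$.
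\end{proof}

\subsection{Comparison with topological cyclic homology}

\begin{prop}\label{prop:AS}
If $LM=0$, then the diagonal $\TC(M)\to\TF(M)^{\phi=1}$ induces an equivalence $L\TC(M)\simeq\bD(\Psi(M))^{\phi=1}$.
\end{prop}
\begin{proof}
We may check this modulo $\fm$. Since $\bar M[1/u]=0$, the homotopy orbits of $\bar M$ vanish after inverting $u$. Together with \eqref{eq:TFt}, this gives
\[\bar M^{hS^1}[1/u]\simeq\bar M^{tS^1}[1/u]\simeq\TF(\bar M)[1/x].\]
Passing to the colimit along $\phi$ does not change fixed points. Hence $\TC(\bar M)[1/u]\simeq N[1/x]^{\phi=1}$ for $N=\Psi^0(\bar M)[1/u]$.

Let $Z$ be the fiber of $N\to N^\wedge_x$. Then $x$ acts invertibly on $Z$, and it remains to show that $1-\phi$ is bijective on $\pi_*Z$. After conjugating by $x$, this operator becomes $1-x^{q-1}\phi$. On a derived $x$-complete module, $1-x^a\phi$ is bijective for all $a\geq1$, because $x^a\phi$ is nilpotent modulo each power of $x$. This applies to $\pi_*N^\wedge_x$. It also applies to $\pi_*\TF(\bar M)$, since $\bar M^{hS^1}$ and all bounded below modules are $x$-complete. Taking colimits shows that $1-x^{q-1}\phi$ is bijective on $\pi_*N$. The five lemma finishes the proof.
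\end{proof}

Recall that $\THH(\bS[z])$ has a cyclotomic summand $P=\bigoplus_{j\geq0}\Sigma^\infty_+S^1/C_{p^j}$. Its Frobenius identifies the summand $j+1$ with the pullback of the summand $j$ along the $p$-th power map; see \cite{Spe20}.

\begin{prop}\label{prop:criterion}
If $LM=0$ and $L\TC(M\otimes P)=0$, then $\Psi(M)$ is almost zero.
\end{prop}
\begin{proof}
The orbit $S^1/C_{p^j}$ is the unit sphere of a representation with Euler class $[p^j](t)$, and the Thom classes are compatible with pullback. Moving the direct sum outside of $(-)^{hS^1}$ and $(-)^{tS^1}$ therefore gives a map to $\TC(\bar M\otimes P)$ from
\[Z=\mathrm{cofib}\Big(\bigoplus_j\bar M^{hS^1}/[p^j](t)\xrightarrow{\varphi-\can}\bigoplus_j\bar M^{tS^1}/[p^j](t)\Big).\]
We claim that this map is an equivalence.

After inverting $u$, the target vanishes by hypothesis. So does $Z$, because $[p^j](t)=u^{q^j-1}t^{q^j}$ acts invertibly on $\bar M^{hS^1}[1/u]\simeq\bar M^{tS^1}[1/u]$. Now replace $\bar M$ by $\bar M/u$. The comparison map for $(-)^{hS^1}$ is an equivalence modulo $t$. So $t$ acts invertibly on its fiber $Q$, and $\can\colon Q\to Q[1/t]$ is an equivalence. By \eqref{eq:phi}, the image of $\varphi$ on $\pi_*Q$ is divisible by $u^2$, so it is zero. Thus $\varphi-\can$ is an equivalence on $Q$. This proves the claim, and in particular $Z$ is bounded below.

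In low degrees, $\can$ is an isomorphism on all summands at once. Therefore, for $i\ll0$,
\[0=\pi_iZ\cong\colim_j\pi_i\big(\bar M^{hS^1}/[p^j](t)\big)\cong\pi_i\big(\Psi^0(\bar M)/t_0\big).\]
We conclude by applying Lemma~\ref{lem:bounded} and inverting $u$.
\end{proof}

\begin{nota}
For an $L_n$-local $\bE_1$-ring $A$, we put $\Psi_A=\Psi(e\otimes\THH(\tau_{\geq0}A))$ and $\bD_A=\bD(\Psi_A)$.
\end{nota}

\begin{cor}\label{cor:rings}
On $L_n$-local rings, the functor $A\mapsto\Psi_A\in\cA$ inverts $K(n)$-equivalences and preserves filtered colimits, finite products and binary tensor products. For $R$-algebras, we have $\Psi_A\hot_{\Psi_R}\Psi_B\simeq\Psi_{A\otimes_RB}$. Moreover,
\[L(E\otimes\K(A))\simeq\bD_A^{\phi=1}.\]
\end{cor}
\begin{proof}
Let $a\to a'$ be a $T(n)\oplus T(n+1)$-equivalence of connective rings, and let $X$ be the cofiber of $\THH(a)\to\THH(a')$. Then $LX=0$. By purity for $a[z]\to a'[z]$, we have
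\[L\TC(e\otimes X\otimes P)\simeq L(e\otimes\TC(X\otimes P))=0.\]
So $\Psi(e\otimes X)$ is almost zero by Proposition~\ref{prop:criterion}. Up to such equivalences, $\tau_{\geq0}$ commutes with all the operations in the statement. Now apply Proposition~\ref{prop:kunneth}, using the bar construction for relative tensor products. The last formula follows from purity and Proposition~\ref{prop:AS}.
\end{proof}

\section{Dualizable Frobenius modules}\label{sec:frob}

Let $\Lambda^0$ be the integral closure of $\cO$ in a filtered union of finite \'etale $F$-algebras, and let $\Lambda$ be its $x$-completion. Examples are $\cO$ and $\cO_C$. The ring $\Lambda^0$ is coherent, and each of its connected components is a valuation ring of rank one. A \emph{Frobenius module over $\Lambda$} is an $E(\Lambda)$-module in $\cA$ with an automorphism $\phi$ that is semilinear for the $q$-th power map. We prove that the dualizable ones have finite rank.

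\begin{prop}\label{prop:finite}
Let $N$ be a Frobenius module over $\Lambda$ that is dualizable as a module.
\begin{enumerate}
\item The $x$-power torsion of $\pi_*\bar N$ is annihilated by $\fn$.
\item Each $\pi_i\bar N[1/x]$ is finite projective over $\Lambda[1/x]$, and the image of $\pi_i\bar N$ in it is bounded.
\item For every $E(\Lambda)$-module $N'$ in $\cA$, we have
\[L\big(\bD(N)\otimes_{E(\Lambda[1/x])}\bD(N')\big)\simeq\bD(N\hot_{E(\Lambda)}N').\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $B=E(\Lambda)$, $W=\pi_*\bar N$ and $\epsilon=1/q\leq1/4$. Represent $N$ and its dual $N^\vee$ by complete $B$-modules. The coevaluation is a map out of $\fa\hot B$. It therefore gives a class $c\in\pi_0(N^\vee\hot_B\bar N)$ that represents $x^\epsilon\cdot\mathrm{id}_{\bar N}$.

We first prove (1). The $\bar B$-module $\bar N/x$ is a filtered colimit of modules $Q$ in the thick subcategory generated by $\bar B/x$. Modulo $x$, the completed tensor product is the ordinary one, so the reduction of $c$ lifts to some $N^\vee\otimes_BQ$. This means that $x^\epsilon\colon\bar N\to\bar N/x$ factors through $Q$ in $\cA$. Hence $x^{2\epsilon}(W/xW)$ is a subquotient of $\pi_*Q$, which is finitely presented over $\Lambda^0[u^{\pm1}]$ by coherence.

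Let $T\subset W$ be the $x$-power torsion, so that $T/xT\subset W/xW$. Let $T_\xi$ be its localization at a connected component $\xi$ of $\Lambda^0$. Over a valuation ring of rank one, a subquotient of a finitely generated module is finitely generated up to a quotient killed by $x^\epsilon$. So $x^{3\epsilon}T_\xi\subset T'+xT_\xi$ for a finitely generated $T'\subset T_\xi$. If $x^b$ kills $T'$, then
\[x^{b+3\epsilon}T_\xi\subset x^{b+1}T_\xi,\]
and so $x^{b+3\epsilon}T_\xi$ is $x$-divisible. The Frobenius fixes idempotents, so it acts on $T_\xi$. Applying $\phi^{-j}$ for all $j$ shows that $\fn T_\xi$ is $x$-divisible. As $\xi$ was arbitrary, $\fn T$ is $x$-divisible. Since $W$ is derived $x$-complete, $\fn T=0$.

Statement (1) also applies to $N^\vee$. Torsion free $\Lambda^0$-modules are flat, so $W/xW$ is almost flat over $\Lambda/x$. The K\"unneth spectral sequence now shows that
\[\pi_*\overline{N^\vee}\otimes_{\pi_*\bar B}W/xW\longrightarrow\pi_*(N^\vee\otimes_B\bar N/x)\]
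is an almost isomorphism. Therefore $x^\epsilon c$ is congruent modulo $x$ to a finite sum of elementary tensors. In other words, there is an endomorphism $\alpha$ of $\bar N$ such that $x^{2\epsilon}(1-x^{1-2\epsilon}\alpha)$ factors in $\cA$ through a finite sum of shifts of $\bar B$. The second factor is invertible by completeness, so $x^{2\epsilon}\cdot\mathrm{id}_{\bar N}$ has such a factorization. This proves (2).

Modulo $\fm$, the map in (3) is $\bar N[1/x]\otimes_BN'\to(\bar N\hot_BN')[1/x]$. It is natural in the $\bar B$-module $\bar N$. By the factorization, it is a retract of the same map for a finite free module, which is an equivalence.
\end{proof}

\begin{prop}\label{prop:RH}
Let $N$ be a dualizable Frobenius module over $\cO_C$. Then $V=\bD(N)^{\phi=1}$ is a perfect $E$-module, and the functor $N\mapsto V$ is symmetric monoidal. There is a symmetric monoidal natural equivalence $V\otimes_EE(\cO_C)\simeq N$ in $\cA$.
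\end{prop}
\begin{proof}
Each $\pi_i\bar N[1/x]$ is a finite dimensional $C$-vector space with a bijective $q$-linear operator $\phi$. By Lang's theorem, $\phi-1$ is surjective on it, and its kernel $W_i$ is an $\bF_q$-form. Thus $\pi_i\bar V=W_i$ is finite, $V$ is perfect and $V\otimes_EE(C)\simeq\bD(N)$. Monoidality follows from Proposition~\ref{prop:finite}(3).

The image of $\pi_i\bar N$ in $W_i\otimes C$ is bounded, spans, and is stable under $\phi^{\pm1}$. It therefore lies between $W_i\otimes\fn\cO_C$ and $W_i\otimes\cO_C$. Choose the local representative $N\simeq\lim_jx_j^{-1}N$. By Proposition~\ref{prop:finite}(1), the tower $\pi_i(\bar N[1/x]/x_j^{-1}\bar N)$ is pro-isomorphic to $W_i\otimes C/x_j^{-1}\cO_C$. Hence
\[\pi_i(\bar N[1/x]/\bar N)\cong W_i\otimes\lim_jC/x_j^{-1}\cO_C.\]
The operator $\phi^{-1}$ is locally nilpotent on each term, so $1-\phi$ is bijective on the limit. Thus $N^{\phi=1}\simeq V$. This gives the natural map $V\otimes_EE(\cO_C)\to N$, and we have just seen that it is an almost isomorphism on homotopy modulo $\fm$.
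\end{proof}

\section{Coefficients in the Lubin--Tate tower}

To apply Section~\ref{sec:frob} to $R$-algebras, we need to know the coefficient ring $\Psi_R$ and its Frobenius. We determine them in this section.

\subsection{The character map}\label{sec:char}

For a complete $\bA$-module $N$, we put
\[N^\sharp=L_{K(n)}(N\otimes_Se^{tC_p})=L_{K(n)}\big(N[1/x_0]/x_{-1}\big),\]
where $S$ is the zeroth term of $S_\infty$. This is a lax symmetric monoidal functor from $\cA$ to $E$-modules with an action of the circle $S^1/C_p$. By \eqref{eq:TFt}, there is an equivariant, lax symmetric monoidal transformation
\begin{equation}\label{eq:beta}
\beta\colon M\xrightarrow{\varphi_p}M^{tC_p}\simeq\TF(M)\otimes_Se^{tC_p}\longrightarrow\Psi(M)^\sharp.
\end{equation}

In $\pi_0\bA/I_n=\cO[[u_n]]$, the series $x_0$ has constant term $x$, and all of its coefficients lie in $\fn$. The formula for the $p$-series and Weierstrass preparation give
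\[x_{-1}=(\text{unit})\cdot x_0^{p^n}(u_n-\varpi),\qquad|\varpi|=|x|^{q-p^n}.\]
For $\Lambda$ as in Section~\ref{sec:frob}, let $\theta\colon\Lambda[[u_n]]\to\Lambda$ send $u_n$ to $\varpi$. Then $|\theta(x_0)|=|x|$. It follows that $E(\Lambda)^\sharp$ is even periodic, that $I_n$ is generated by a regular sequence in it, and that $\theta$ identifies $\pi_0E(\Lambda)^\sharp/I_n$ with $\Lambda[1/x]$.

Let $\cG$ be the pullback to $\cO$ of the formal group of $E$ along $\theta$. It has height $n$ over $F$, and it is $\bG$-equivariant by functoriality. We write $E_n(C)=E(\cO_C)^\sharp$; this is the Lubin--Tate theory of $\cG_C$.

Let $\Ig$ be the set of pairs $(\iota,\alpha)$, where $\iota\colon\bF_{p^n}\to C$ is an embedding and $\alpha$ is an isomorphism from $\cG_C$ to the Honda formal group of height $n$. It is a $\bG_n$-torsor with a commuting action of $\Pi$. We fix a base point, which defines $\rho\colon\Pi\to\bG_n$.

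\begin{lem}\label{lem:onto}
The map $\rho$ is surjective.
\end{lem}
\begin{proof}
Write $\bG_n=D^\times/p^\Z$, where $D$ is the division algebra of invariant $1/n$. The group $\cG$ is defined over $F_0=\bF_q((\varpi))$. By \cite[Theorem 3.5]{Gro79}, the inertia group of $F_0$ maps onto $\cO_D^\times$. The $q$-th power map generates $\Gal(\bF_{p^n}/\bF_p)$. So $\Gal_{F_0}$ maps onto $\bG_n$, and $\Gal_F$ maps onto $\Gal(\bF_{p^n}/\bF_p)$.

The points $\theta(x_j)$ generate the $p$-power torsion of $\cG(\cO_C)$, which is isomorphic to $\Q_p/\Z_p$. Moreover, $\theta(x_j)^{q^j}$ converges to $x$. Hence $F$ is the completion of an abelian extension of the perfection of $F_0$. It follows that $\rho(\Gal_F)$ contains the commutator subgroup of $\bG_n$, which is the kernel of the reduced norm on $\cO_D^\times$.

Let $\Pi^0\subset\Pi$ be the subgroup that acts trivially on the residue field of $C$. It remains to show that $\mathrm{Nrd}\circ\rho\colon\Pi^0\to\Z_p^\times$ is onto. The top exterior power of the Dieudonn\'e module of $\cG[p^\infty]$ over $\cO_C$ is a crystal of rank one. It is therefore constant, and $\Pi^0$ acts on it by a character. On the special fiber, this character is the reduced norm of the height $n+1$ stabilizer group, which is onto. On the generic fiber it is $\mathrm{Nrd}\circ\rho$, since the \'etale quotient has the invariant generator $(\theta(x_j))_j$.
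\end{proof}

\subsection{Identifying the coefficient ring}

\begin{prop}\label{prop:coeff}
For $R=E_n^{hH}$, there is a natural equivalence $\Psi_R\simeq E(\Lambda_H)$ of $\bE_\infty$-algebras in $\cA$, with $\Lambda_H$ as in Section~\ref{sec:frob}. The $\Pi$-set of $\cO$-algebra maps $\Lambda_H\to\cO_C$ is $\Ig/H$.
\end{prop}
\begin{proof}
Let $U_0\subset U$ be open subgroups of $\bG_n$ with $U_0$ normal. Let $B_0$ and $B$ be the values of $\Psi$ on $E_n^{hU_0}$ and $E_n^{hU}$. The Galois property of the Lubin--Tate tower \cite{DH04,Rog08} and Corollary~\ref{cor:rings} give
\begin{equation}\label{eq:galois}
B\hot_\bA B_0\simeq\prod_{\bG_n/U}B_0.
\end{equation}
We have $L\K(E_n)\neq0$ by \cite{Yua26}. So $\Psi_{E_n}$ is nonzero in $\cA$, and hence so is $B_0$.

In $\cA$, homotopy orbits and fixed points of finite groups agree, because this holds for $K(n+1)$-local spectra \cite{CSY22}. Thus they commute with tensor products and preserve dualizable objects. By \eqref{eq:galois}, the maps $\bA\to B_0^{h\bG_n/U_0}$ and $B\to B_0^{hU/U_0}$ become equivalences after tensoring with $B_0$. By Lemma~\ref{lem:faithful}, they are equivalences. So $B_0$ is a Galois extension of the unit, and it is dualizable by the formal argument of \cite[Proposition 6.2.1]{Rog08}. It follows that $B$ is dualizable.

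By Proposition~\ref{prop:finite}(3), the functor $\bD$ preserves \eqref{eq:galois}. The algebra $\bD(B_0)$ is nonzero by Proposition~\ref{prop:finite}(1), so it maps to some $E(\Omega)$. After base change to $E(\Omega)$, the algebra $\bD(B)$ splits. Therefore $\bD(B)=E(F_U)$ for a finite \'etale $F$-algebra $F_U$. The algebra $F_{U_0}$ is Galois with group $\bG_n/U_0$, and $F_U$ is its ring of $U$-invariants.

Let $\Lambda_U$ be the integral closure of $\cO$ in $F_U$. The image of $\pi_0\bar B$ in $F_U$ is a bounded subring that spans and is stable under $\phi^{-1}$. So it lies between $\fn\Lambda_U$ and $\Lambda_U$. The algebra $B'=B\times_{B\hot E}E$ is an extension of $E$ by $\fa\hot B$. Proposition~\ref{prop:finite}(1) now shows that $\pi_*\bar B'=(\bF_q+\fn\Lambda_U)[u^{\pm1}]$. The ring $\bF_q+\fn\Lambda_U$ is perfect, so we obtain natural almost equivalences
\begin{equation}\label{eq:zigzag}
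B\longleftarrow B'=E(\bF_q+\fn\Lambda_U)\longrightarrow E(\Lambda_U).
\end{equation}
Since $E_n^{hH}=L_{K(n)}\colim_{U\supset H}E_n^{hU}$, taking completed colimits proves the first claim.

For $H=1$, the map $\beta$ restricts to an $\bE_\infty$-map $f\colon\tau_{\geq0}E_n\to E(\Lambda_1)^\sharp$, which extends over $E_n$ as the target is $K(n)$-local. Modulo $I_n$, it yields a pair $(\iota,\alpha)$ over $\Lambda_1[1/x]$. We get a map from the set of points of $\Lambda_1$ to $\Ig$, which is $\bG_n\times\Pi$-equivariant by naturality. As a map of $\bG_n$-torsors, it is bijective. The general case follows by taking quotients.
\end{proof}

\begin{prop}\label{prop:frobenius}
The automorphism $\phi$ of $\Psi_R$ is induced by the $q$-th power map of $\Lambda_H$.
\end{prop}
\begin{proof}
We may assume that $H=1$, and we write $\Lambda=\Lambda_1$. For an $\bE_\infty$-ring $Z$ with $C_p$-action, let
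\[\nu\colon Z\to(Z^{\otimes p})^{tC_p}\to Z^{tC_p}\]
be the Tate diagonal followed by the counit $C_p\otimes Z\to Z$. For a trivial action this is the Tate-valued Frobenius. Put $M=e\otimes\THH(\tau_{\geq0}E_n)$, and let $i\colon\tau_{\geq0}E_n\to M$ be the inclusion. Then $\varphi_pi=\nu i$ by \cite[Corollary IV.2.3]{NS18}. Naturality of $\nu$ gives
\begin{equation}\label{eq:nu}
\nu\circ(\varphi_pi)=\varphi_p^{tC_p}\circ(\varphi_pi)\colon\tau_{\geq0}E_n\to(M^{tC_p})^{tC_p}.
\end{equation}

We first transport this identity to $E(\Lambda)$. Let $Y$ be a $[p](t)$-complete $\bE_\infty$-$S$-algebra, and give $Y_0=Y\otimes_Se^{hC_p}$ the residual circle action. Then $Y_0^{hS^1}=Y$ and $Y_0^{tC_p}=Y[1/[p](t)]/[p^2](t)$. On $Y$, the map $\nu$ is the Tate-valued Frobenius, with the Euler class specialized to $[p](t)$. The total power of a Thom class is a Thom class, so $\nu(t)$ is a unit multiple of $\prod_{a=0}^{p-1}[1+ap](t)$. This is a unit. Thus $\nu$ extends to a natural map $Y_0[1/t]\to Y_0^{tC_p}$, whose source and target depend only on $Y[1/t]$. We apply this to the maps $M^{tS^1}\leftarrow\TF(M)\to\Psi(M)$ and to \eqref{eq:zigzag}, in which the backward arrows are equivalences after inverting $t$. The map $\varphi_p^{tC_p}$ is the base change of $\varphi$, which is covered by $\phi$. So \eqref{eq:nu} says that $\nu f=\phi f$ for the two maps
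\[\nu,\phi\colon E(\Lambda)[1/x_0]/x_{-1}\longrightarrow E(\Lambda)[1/x_{-1}]/x_{-2}.\]

We now reduce modulo $I_n$. On $\pi_0$, both rings become $\Lambda[1/x]$, through $u_n\mapsto\varpi$ and $u_n\mapsto\varpi^q$. Their formal groups become $\cG$ and the Frobenius twist $\cG^{(q)}$. The Tate-valued Frobenius of spherical Witt vectors is the Witt vector Frobenius \cite[Example 6.14]{Yua23}, so $\nu$ reduces to the $p$-th power map of $\Lambda[1/x]$. It therefore induces an isomorphism $b\colon\cG^{(q)}\to\cG^{(p)}$ over $\Lambda[1/x]$. The series $b(y)$ is a specialization of the total power of the coordinate $y\in E^0(BS^1)$; compare \cite{And95}. It has coefficients in $\cO$ and reduces to $y^p$ modulo $\fn$.

Write the $p$-series of $\cG^{(p)}$ as $b'(y^{p^n})$. Then $b'$ is also a homomorphism $\cG^{(q)}\to\cG^{(p)}$ that reduces to $y^p$. By rigidity of homomorphisms between formal groups of finite height, $b=b'$. The Honda formal group of height $n$ has $p$-series $y^{p^n}$, so $\alpha^{(p)}\circ b'=\alpha^{(q)}$. The identity $\phi f=\nu f$ now reads
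\[\phi(\iota,\alpha)=(\iota^p,\alpha^{(p)}\circ b)=(\iota^q,\alpha^{(q)}).\]
By Proposition~\ref{prop:coeff}, the coefficients of $(\iota,\alpha)$ generate $\Lambda[1/x]$ topologically over $F$. This gives the result.
\end{proof}

\section{Smooth and proper algebras}

This section contains the proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:C}.

\subsection{Morita invariance and duality}

For an $R$-algebra $A$, let $\cC_A\subset\Perf(A)$ be the thick subcategory generated by $A\otimes\bM$. Then $\cC_A\otimes_R\cC_B\simeq\cC_{A\otimes_RB}$. These $R$-linear categories thus form a symmetric monoidal category with unit $\cC_R$.

\begin{prop}\label{prop:morita}
There is a symmetric monoidal functor that sends $\cC_A$ to the Frobenius module $\Psi_A$ over $\Lambda_H$. If $A$ is smooth and proper, then $\cC_A$ and $\Psi_A$ are dualizable.
\end{prop}
\begin{proof}
For a small stable category $\cC$, let $\cC^\oplus$ be the stable envelope of its underlying additive category. This construction is lax symmetric monoidal, being the composite of a symmetric monoidal functor with its right adjoint. It is the filtered colimit of the categories $\Perf(\tau_{\geq0}\End(Y))$, where $Y$ runs over the sums of finite sets of objects. So $\cC\mapsto\Psi(e\otimes\THH(\cC^\oplus))$ is a lax symmetric monoidal functor. On an $R$-linear category its value is $\colim_Y\Psi_{\End(Y)}$.

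Suppose that $Y$ is a summand of $Y'$, and that $Y'\otimes\bM$ lies in the thick subcategory generated by $Y$. The Verdier quotient of $\Perf(\End(Y'))$ by $\Perf(\End(Y))$ is then $\Perf(B)$ for an $R$-algebra $B$ with $B\otimes\bM=0$. By purity, $L\K(B[z])=0$. Localization and purity show that $L\TC$ takes the same value on $\tau_{\geq0}\End(Y)[z]$ and $\tau_{\geq0}\End(Y')[z]$. Hence $\Psi_{\End(Y)}\simeq\Psi_{\End(Y')}$ by Proposition~\ref{prop:criterion}. It follows that our functor takes the value $\Psi_A$ on both $\Perf(A)$ and $\cC_A$. It is symmetric monoidal by Corollary~\ref{cor:rings}, and it lands in Frobenius modules by Proposition~\ref{prop:frobenius}.

The bimodule $A$ defines the evaluation and coevaluation of the usual duality between $A$-modules and $A^{\op}$-modules. Definition~\ref{def:sp} says that these restrict to functors $\cC_{A\otimes_RA^{\op}}\to\cC_R$ and $\cC_R\to\cC_{A^{\op}\otimes_RA}$.
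\end{proof}

The base point of $\Ig$ gives a $\Gamma$-equivariant map $\Lambda_H\to\cO_C$. For smooth and proper $A$, we define
\[\Psi_{A,C}=\Psi_A\hot_{E(\Lambda_H)}E(\cO_C),\qquad V(A)=\bD(\Psi_{A,C})^{\phi=1}.\]

\subsection{Proof of Theorem~\ref{thm:A}}

By Propositions~\ref{prop:morita} and~\ref{prop:RH}, the module $V(A)$ is perfect and $V$ is symmetric monoidal. This proves (1). The next two propositions give (2) and (3).

\begin{prop}
The module $V(A)$ has a continuous semilinear action of $\Gamma$, compatible with tensor products, and $L\K(A)\simeq V(A)^{h\Gamma}$.
\end{prop}
\begin{proof}
Recall that $L(E^{\otimes\bullet+1})=E(\Cont(\bG^\bullet,\bF_q))$, and that $LX\simeq\mathrm{Tot}\,L(E^{\otimes\bullet+1}\otimes X)$ for every spectrum $X$ \cite{DH04}. Let $e^\bullet$ be the connective cover of this cosimplicial ring, and put
\[\bD_A^\bullet=\bD\Psi\big(e^\bullet\otimes\THH(\tau_{\geq0}A)\big).\]
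This is a cosimplicial object, because the $s+1$ maps $e\to e^s$ give the same ideal $\fm$, and the same classes $u$ and $x$ up to units. By purity and Proposition~\ref{prop:AS},
\begin{equation}\label{eq:tot}
L\K(A)\simeq\mathrm{Tot}\,(\bD_A^\bullet)^{\phi=1}.
\end{equation}
As for $s=0$, we have $\Psi(e^s)\simeq E(\Cont(\bG^s,\cO))$ in $\cA$. Propositions~\ref{prop:kunneth} and~\ref{prop:coeff} then give $\bD_R^\bullet=E(\Cont(\bG^\bullet,\Lambda_H[1/x]))$, and $\phi$ is induced by the $q$-th power map. By Propositions~\ref{prop:kunneth} and~\ref{prop:finite}(3), the module $\bD_A^\bullet$ is cartesian over $\bD_R^\bullet$.

The base point gives a map of cosimplicial rings $\bD_R^\bullet\to E(\Cont(\Gamma^\bullet,C))$ that commutes with $\phi$. All coherences are automatic, by item \eqref{it:LT} of Section~\ref{sec:not}. Let $\bD_{A,C}^\bullet$ be the base change of $\bD_A^\bullet$ along this map. In degree $s$ it is $V(A)\otimes_EE(\Cont(\Gamma^s,C))$. The map $a\mapsto a^q-a$ is surjective on $\Cont(\Gamma^s,C)$, with kernel $\Cont(\Gamma^s,\bF_q)$. Hence $V^\bullet=(\bD_{A,C}^\bullet)^{\phi=1}$ is a cartesian module with $V^0=V(A)$, and it is symmetric monoidal in $A$. By \eqref{eq:tot}, it remains to prove that $\mathrm{Tot}\,\bD_A^\bullet\to\mathrm{Tot}\,\bD_{A,C}^\bullet$ is an equivalence.

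We may tensor with a finite spectrum $Y$ of type $n+1$. Call a $\phi$-module over $\pi_0\bD_R^s$ \'etale if it is a finite extension of finite projective $\pi_0\bD_R^s/\fm$-modules on which $\phi$ is bijective. Such modules correspond to \'etale local systems of finite $\pi_0E$-modules. So they are closed under kernels, cokernels and extensions, and base change is exact on them. The module $E\otimes Y$ lies in the thick subcategory generated by $\bar E$. By Proposition~\ref{prop:finite}(2), the groups $\pi_i(\bD_A^s\otimes Y)$ are therefore \'etale and compatible with base change.

We filter these groups by the powers of $\fm$. This reduces us to showing that
\[H^*_{\mathrm{cts}}(\bG,W)\longrightarrow H^*_{\mathrm{cts}}(\Gamma,W\otimes_{\Lambda_H[1/x]}C)\]
is an isomorphism for every finite projective $\Lambda_H[1/x]$-module $W$ with a continuous semilinear action of $\bG$. By Proposition~\ref{prop:coeff} and Lemma~\ref{lem:onto}, there are isomorphisms of v-stacks
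\[\mathrm{Spa}(\Lambda_H[1/x])/\bG\cong(\mathrm{Spa}(C)\times\Ig/H)/\Pi\cong\mathrm{Spa}(C)/\Gamma.\]
Vector bundles on affinoid perfectoid spaces have no higher v-cohomology \cite[\S17.1]{SW20}. So both sides compute the cohomology of the vector bundle defined by $W$ on this stack.
\end{proof}

\begin{prop}\label{prop:HT}
There is an $S^1$-equivariant equivalence
\[L_{K(n)}\big(\HH(A/R)\otimes_RE_n(C)\big)\simeq V(A)\otimes_EE(\cO_C)^\sharp.\]
The circle acts on the left through $\HH(A/R)$ and on the right through $E(\cO_C)^\sharp$.
\end{prop}
\begin{proof}
The ring $R$ is a $K(n)$-local filtered colimit of separable algebras, so $L_{K(n)}\THH(R)\simeq R$ \cite[Chapter 9]{Rog08}. Thus \eqref{eq:beta} gives equivariant maps $R\to E_n\to E(\cO_C)^\sharp$. The space of $E_n$-algebra automorphisms of $E_n(C)$ is discrete, so the circle acts trivially on it as an $R$-algebra.

The maps $\THH(\cC_A^\oplus)\to\THH(\cC_A)\to\THH(A)$ are $K(n)$-equivalences. Extending $\beta$ linearly, we therefore get an equivariant, lax symmetric monoidal transformation
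\[L_{K(n)}\big(\HH(A/R)\otimes_RE_n(C)\big)\longrightarrow\Psi_{A,C}^\sharp\]
of functors of $\cC_A$ with values in $K(n)$-local $E_n(C)$-modules. By Proposition~\ref{prop:RH}, the target is $V(A)\otimes_EE(\cO_C)^\sharp$. So both functors are symmetric monoidal on smooth and proper algebras. A monoidal transformation between such functors is invertible on dualizable objects, and $\cC_A$ is dualizable.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:C}}

We have $L_{T(m)}\K(A)=0$ for $m\geq n+2$ by \cite{LMMT24}. Base change from $R$ to $E_n(C)$ is faithful on $K(n)$-local modules, so $V(A)\neq0$ by Theorem~\ref{thm:A}(3). Choose $i$ with $W=\pi_i\overline{V(A)}\neq0$. By Corollary~\ref{cor:rings}, it suffices to show that $\phi-1$ has nonzero cokernel on $\pi_i\bar\bD_A$.

The base point maps $\Lambda_H[1/x]$ onto the fixed field in $C$ of $G'=\Gamma\cap\Gal_F$. So this cokernel surjects onto $H^1(G',W)$. Extend the action on $W$ to an open subgroup $G_1\supset G'$ of $\Gal_F$. The group $H^1(G_1,W)$ is the cokernel of $\phi-1$ on a nonzero \'etale $\phi$-module over a finite extension of $\bF_q((x))$. It is infinite, since $\phi-1$ multiplies large pole orders by $q$, up to a bounded error.

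Let $G_\infty=\ker\rho\cap\Gal_F$. The restriction map $H^1(G_1,W)\to H^1(G_\infty,W)$ has kernel $H^1(G_1/G_\infty,W^{G_\infty})$. This is finite, because $G_1/G_\infty$ is a compact $p$-adic Lie group. The restriction factors through $H^1(G',W)$, which is therefore infinite. Hence $L\K(A)\neq0$.

If $A$ is Azumaya, then $L_{K(n)}\HH(A/R)$ is invertible, so the hypothesis holds. For Morava K-theory we verify it in the next section. \qed

\section{On the algebraic K-theory of Morava K-theory}

We now deduce Corollary~\ref{cor:B}, using Angeltveit's analysis of quotients of even rings. Let $R=\widehat{E(n)}$, which is $E_n^{hH}$ for $H=\bF_{p^n}^\times\rtimes\Gal(\bF_{p^n}/\bF_p)$. Let $A=R/v_i$ for some $0\leq i<n$, where $v_0=p$. We recall the following from \cite[\S\S3--5]{Ang08}.
\begin{enumerate}
\item[(a)] Every $A_m$-structure on $A$ extends to an $\bE_1$-$R$-algebra structure. The $A_m$-structures that extend a given $A_{m-1}$-structure form a torsor under $\pi_{2mp^i-2}A$.
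\item[(b)] The ring $\pi_*(A\otimes_RA^{\op})$ is an exterior algebra over $A_*$ on one generator. The Hochschild cohomology ring is $R_*[[\sigma]]/(v_i-f(\sigma))$ with $f(0)=0$. The class $\sigma$ is detected by this exterior algebra, viewed as an extension of $A_*$ by a shift of $A_*$.
\item[(c)] The coefficient of $\sigma^{m-1}$ in $f$ is determined by the $A_m$-structure. Changing that structure by $c$ changes the coefficient by $\pm mc$, with one term for each of the $m$ associahedra on the boundary of the $m$-th cyclohedron.
\end{enumerate}

\begin{lem}\label{lem:smooth}
If $f\not\equiv0$ modulo $I_n$, then $A$ is smooth and proper. There is an algebra structure on $A$ with this property.
\end{lem}
\begin{proof}
Clearly $A$ is a perfect $R$-module. We view $\sigma$ as a bimodule endomorphism of $A$. By (b), its cofiber $A/\sigma$ is a free $A\otimes_RA^{\op}$-module of rank one. So $A/\sigma^a$ is a perfect bimodule for every $a$. If $f\not\equiv0$, then $\sigma$ is nilpotent modulo $I_n$ in Hochschild cohomology, and hence it acts nilpotently on $A\otimes\bM$. This bimodule is then a retract of some $A/\sigma^a\otimes\bM$, so it is perfect.

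For the second claim, choose $m\geq2$ prime to $p$ with $mp^i\equiv1$ modulo $p^n-1$. Then $\pi_{2mp^i-2}A$ contains a power $c$ of $v_n$. If a given structure has $f\equiv0$ modulo $I_n$, we change its $A_m$-structure by $c$ and apply (a) and (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $A$ be $K_n$ or $K(n)$, with any algebra structure over $E_n$ or $\widehat{E(n)}$ respectively. Its Hochschild homology is $I_n$-power torsion. The K\"unneth spectral sequence for it is a divided power algebra on even classes, so it collapses \cite{Ang08}. Thus the Hochschild homology is even and nonzero. In particular it is not $K(n)$-acyclic, which completes the proof of Corollary~\ref{cor:C}.

If $K_n$ is Azumaya, then $\cC_{K_n}$ is invertible. So $V(K_n)$ and $L_{K(n)}\HH(K_n/E_n)$ are invertible modules, and hence they are shifts of $E_{n+1}$ and $E_n$. The $I_n$-power torsion part of $E_n$ has homotopy in the degrees congruent to $n$ modulo $2$. Since $\HH(K_n/E_n)$ is even, its $K(n)$-localization is $\Sigma^nE_n$. Now (1) follows from Theorem~\ref{thm:A}.

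Tensor products of smooth and proper algebras are smooth and proper, and $K(n)=\bigotimes_{i<n}R/v_i$. So Lemma~\ref{lem:smooth} provides the structure in (2). The equivalences follow from purity and Theorem~\ref{thm:A}(2), and $V\neq0$ by Theorem~\ref{thm:A}(3).

Finally, let $n=1$. For every algebra structure on $\KU_p/p$, the series $f$ has order at most $p-1$ modulo $p$; see \cite{Ang08} for odd $p$ and \cite{BL04} for $p=2$. By base change this also holds for $K(1)$, where the order is divisible by $p-1$ for degree reasons. So every structure is smooth and proper by Lemma~\ref{lem:smooth}. The Hochschild homology is a sum of $p-1$ shifts of $\Q_p/\Z_p[v_1^{\pm1}]$ \cite[\S5]{Ang08}. Its $K(1)$-localization is free of rank $p-1$, and Theorem~\ref{thm:A}(3) gives the generic rank of $V$.
\end{proof}

\section{On the degeneration of the Hodge-to-de Rham spectral sequence}

We finish with the two applications to Hochschild homology.

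\begin{proof}[Proof of Theorem~\ref{thm:D}]
The $E_n$-module $X=L_{K(n)}\HH(A/E_n)\otimes Y$ is $K(n)$-locally dualizable, hence perfect. The map $\pi_0E_n\to\pi_0E_n(C)$ is faithfully flat. So it suffices to prove degeneration for $X_C=X\otimes_{E_n}E_n(C)$. By Proposition~\ref{prop:HT}, there is an equivariant equivalence
\[X_C\simeq(V(A)\otimes Y)\otimes_EE(\cO_C)^\sharp.\]
The map $\pi_0E\to\pi_0E(\cO_C)^\sharp$ is flat. Indeed, it factors through the localization at $I_n$, and it takes the regular parameters $p,u_1,\dots,u_{n-1}$ to regular parameters. Hence the image of $\pi_*(V(A)\otimes Y)$ generates $\pi_*X_C$ as a $\pi_0E_n(C)$-module. The circle acts trivially on $V(A)\otimes Y$, so this image consists of permanent cycles. The spectral sequence of $X_C$ is a module over that of $E_n(C)$, which degenerates by evenness. Therefore all differentials vanish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
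We regard $A$ as a smooth and proper algebra over $\Bbbk[u^{\pm1}]\simeq\Bbbk\otimes\KU$. Algebras that are smooth and proper in the usual sense descend along filtered colimits of $\bE_\infty$-rings; see \cite{Toe08} and \cite[\S2]{Mat20}. So we may assume that $\Bbbk$ is finitely generated, with transcendence basis $y_1,\dots,y_d$. Then $\Bbbk$ is a filtered union of \'etale $\Z[y_1^{\pm1},\dots,y_d^{\pm1}]$-algebras. These lift uniquely to \'etale algebras $B$ over the group ring $\KU[\Z^d]$, with colimit $\Bbbk[u^{\pm1}]$. Thus $A$ descends to a smooth and proper algebra $A_B$ over some $B$.

After inverting an element of $\pi_0B$, we may assume that $\HH_*(A_B/B)$ is a finite free $B_*$-module. Suppose that the homotopy fixed point spectral sequence over $\Bbbk$ has a first nonzero differential $d_r$. Then $d_r$ is also the first nonzero differential over $B$. We invert a nonzero entry of its matrix.

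The ring $\pi_0B$ is a finitely generated domain of characteristic zero, so it maps to $\bF_p$ for some prime $p$. The images of the $y_i$ and the Teichm\"uller character define an $\bE_\infty$-map $\KU[\Z^d]\to\KU_p[\bF_p^\times]\to\KU_p$. Since $B$ is \'etale, Hensel's lemma extends it to a map $B\to\KU_p=E_1$. The algebra $A_B\otimes_BE_1$ is smooth and proper, and its differential $d_r$ has a unit entry. This contradicts Theorem~\ref{thm:D}. So the homotopy fixed point spectral sequence of $A$ degenerates, and inverting $t$ gives the statement for periodic cyclic homology.
\end{proof}

\end{document}
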